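\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Near square-root bounds]{Near square-root bounds for lattice points in rotated convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11P21, 42B20. Secondary 11L07}
\keywords{Lattice points, convex domains, rotations, decoupling.}

\begin{abstract}
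For an open and dense set of smooth convex domains of positive curvature in $\R^d$, $d$ large, we show that almost every rotation has lattice remainder $O(t^{(d-1)/2+(1+o(1))/(2d)})$. The exponents previously known for almost every rotation of such a domain were at least $d-2$. Our hypotheses are explicit, and under them both terms of the new exponent are best possible. Without any curvature assumption we obtain the exponent $(d+1)/2+\eps$, provided that the origin is not a center of curvature of the boundary.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Throughout, $\B\subset\R^d$ is a compact convex domain with $C^\infty$ boundary, and the origin is one of its interior points. For a lattice $\Lambda$ of covolume one (classically $\Lambda=\Z^d$) we consider the remainder
\[
P_\B(t)=\#(t\B\cap\Lambda)-|\B|t^d .
\]
For $\theta\in SO(d)$ we write $\B_\theta=\theta\B$.

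When the curvature of $\partial\B$ is positive, Hlawka \cite{Hl} showed that $P_\B(t)$ is both $O(t^{d-2+2/(d+1)})$ and $\Omega(t^{(d-1)/2})$. The lower bound is the square root of the number of lattice points near the boundary. The upper exponent has been reduced slightly (see \cite{Guo1}). For $d\geqslant5$ its conjectured value is $d-2$, which G\"otze \cite{Go2} proved for ellipsoids. The centered ball shows that nothing smaller holds in general.

Vanishing curvature can make the remainder much larger, as it does for the super spheres of Randol \cite{Ra1}. A typical rotation removes this effect; see Randol \cite{Ra2}, Colin de Verdi\`ere \cite{CV}, and Iosevich, Sawyer, and Seeger \cite{ISS}. For boundaries of finite type J.~Guo \cite{Guo2} proved
\begin{equation}\label{guo}
P_{\B_\theta}(t)=O_\theta(t^{d-2+2/(d+1)-\zeta_d})\quad\text{for a.e. }\theta,
\end{equation}
with $\zeta_d\asymp d^{-3}$. The recent survey \cite{Sch} records no improvement of \eqref{guo}.

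Much smaller remainders are expected in generic situations. The exponent $d/2+\eps$ was obtained by Jarn\'ik \cite{Ja} for almost all diagonal ellipsoids and by Schmidt \cite{S1} for almost all lattices. G\"otze \cite{Go1} conjectured $(d-1)/2+\eps$ for balls and generic lattices, and Kelmer \cite{Ke} proved this in mean square. In these results the shape of the domain or of the lattice is random. We keep both shapes fixed, and show that a random orientation already brings the exponent within $O(1/d)$ of Hlawka's lower bound. All our upper bounds hold for every lattice $\Lambda$.

\begin{theorem}\label{generic}
Let $d\geqslant22$. Among the domains of positive curvature there is a set, open and dense in the $C^\infty$ topology, each member of which satisfies
\[
P_{\B_\theta}(t)=O_\theta\big(t^{\frac{d-1}{2}+\frac{1}{2d-3\sqrt{2d}-9}}\big)\quad\text{for a.e. }\theta\in SO(d).
\]
If $d\geqslant14$ and $\B$ is any centered ellipsoid with distinct semi-axes, then for every $\eps>0$
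\[
P_{\B_\theta}(t)=O_{\theta,\eps}\big(t^{\frac{d-1}{2}+\frac{1}{2d-14}+\eps}\big)\quad\text{for a.e. }\theta\in SO(d).
\]
\end{theorem}

We deduce this from a theorem with explicit hypotheses. Let $H$ be the support function of $\B$, and let $\mathfrak g=\R I\oplus\mathfrak{so}(d)$. For $X\in\mathfrak g$ and a function $F$, put $F_X(\xi)=\langle\nabla F(\xi),X\xi\rangle$. Consider the following conditions.
\begin{enumerate}
\item[(C1)] The origin is not a center of principal curvature of $\partial\B$. Equivalently, $|x|$ is a Morse function on $\partial\B$.
\item[(C2)] At every boundary point the principal curvatures are positive and have multiplicity at most $\mu$.
\item[(C3)] For all orthogonal unit vectors $\xi,v$, the linear map $X\mapsto(\nabla H_X(\xi),\nabla^2H_X(\xi)v)$ from $\mathfrak g$ to $\R^{2d}$ has rank at least $3d/2$.
\end{enumerate}

\begin{theorem}\label{main}
Suppose that \textup{(C1)} and \textup{(C2)} hold with $2\leqslant\mu\leqslant d/2-5$. Then
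\begin{equation}\label{maximal}
\sup_{t\geqslant2}\,t^{-\alpha}|P_{\B_\theta}(t)|\in L^2(SO(d))
\end{equation}
for $\alpha=(d-1)/2+9/d$. If \textup{(C3)} also holds, then \eqref{maximal} is true for every
\[
\alpha>\frac{d-1}{2}+\frac1{2d-3\mu-8}.
\]
\end{theorem}

The term of size $1/(2d)$ cannot be removed, even for real analytic boundaries.

\begin{theorem}\label{lower}
Let $d\geqslant6$ and $\Lambda=\Z^d$. Let $\B$ have support function $\langle M\xi,\xi\rangle/|\xi|$, where $M$ is symmetric with eigenvalues in $[1,2)$. Then for every $\theta\in SO(d)$
\[
P_{\B_\theta}(t)=\Omega\big(t^{\frac{d-1}{2}+\frac{d-5}{2(d^2+d+1)}}\big).
\]
\end{theorem}

If $d\geqslant14$ and the eigenvalues of $M$ are distinct, this domain satisfies (C1)--(C3) with $\mu=2$ (Lemma \ref{examples}). Hence the best exponent valid for almost every rotation of every domain in that class is
\[
\frac{d-1}{2}+\frac1{2d}+O(d^{-2}).
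\]

We now allow the curvature to vanish. Condition (C1) alone gives an exponent of about half the size of that in \eqref{guo}.

\begin{theorem}\label{flat}
Let $d\geqslant3$ and suppose that \textup{(C1)} holds. Then \eqref{maximal} is true for every $\alpha>(d+1)/2$.
\end{theorem}

This is stronger than \eqref{guo} when $d\geqslant5$, and it needs no finite type assumption. By Sard's theorem, every domain satisfies (C1) for almost every position of the origin. The super spheres $\sum x_i^\omega\leqslant1$ with even $\omega\geqslant4$ also satisfy it, since $\sum x_i^\omega$ is a Morse function on $S^{d-1}$. The centered ball shows that (C1) cannot simply be omitted.

By Fubini's theorem, Theorem \ref{generic} also improves Schmidt's exponent $d/2$ for balls when $d\geqslant14$. We neither prove nor disprove G\"otze's conjecture, since the domains in Theorem \ref{lower} are not generic ellipsoids.

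\begin{remark}
The main tool is the decoupling theorem for systems of quadratic forms of S.~Guo, Oh, Zhang, and Zorin-Kranich \cite{GOZZ}, which builds on Bourgain and Demeter \cite{BD}. We transfer it to variable coefficients by induction on scales, an idea of Pramanik and Seeger \cite{PS} and of Beltran, Hickman, and Sogge \cite{BHS}. It applies because infinitesimal rotations act on the second fundamental form by commutators. Under (C2) these span so many quadratic forms that moments of order comparable to $d$ can be estimated. Lemma \ref{tubes} is in the spirit of the moment bounds of Eskin, Margulis, and Mozes \cite{EMM}. The proof of Theorem \ref{lower} combines Dirichlet's pigeonhole principle with positivity, as is usual for $\Omega$-results (compare Soundararajan \cite{So}).
\end{remark}

{\it Notations:} We put $n=d-1$, $e(x)=\exp(2\pi ix)$, and $\widehat f(\xi)=\int f(x)e(-\langle x,\xi\rangle)\,dx$. The spectrum of $f$ is the support of $\widehat f$. The dual of a lattice $L$ is $L^*$. The gauge of $\B$ is $G$, so that $t\B=\{G\leqslant t\}$. We let
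\[
\G=\{s\theta:1/8\leqslant s\leqslant8,\ \theta\in SO(d)\},
\]
with the measure $ds\,d\theta$. A family of functions is \emph{uniformly smooth} if the derivatives of each order are uniformly bounded. The letter $N$ denotes an arbitrarily large constant. Implicit constants may depend on $\B,\Lambda,\eps,N$.

{\it Structure of the paper:} In \S\ref{geometry} and \S\ref{exponent} we study the three conditions and compute a decoupling exponent. In \S\ref{frequency} we split the remainder into dyadic frequency ranges. Theorems \ref{generic} and \ref{main} are proved in \S\ref{positive}, Theorem \ref{flat} in \S\ref{vanishing}, and Theorem \ref{lower} in \S\ref{omega}. Appendix \ref{appA} contains auxiliary lemmas, and Appendix \ref{appB} the variable coefficient decoupling inequality.

\section{Geometric Preliminaries}\label{geometry}

Let $F=G$, or $F=H$ if the curvature is positive. For a unit vector $\xi$ write
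\[
A=\nabla^2F(\xi),\qquad\nabla F(\xi)=h\xi+h'\ee,\qquad E=\{\xi,\ee\}^\perp .
\]
Here $h=F(\xi)>0$, $h'\geqslant0$, and $\ee\perp\xi$ is a unit vector, which may be chosen freely if $h'=0$. We have $A\xi=0$. If $F=H$, the eigenvalues of $A$ on $\xi^\perp$ are the principal radii of curvature at $\nabla H(\xi)$. Differentiation gives
\begin{equation}\label{derivatives}
\nabla F_X(\xi)=AX\xi+X^t\nabla F(\xi),\qquad
\nabla^2F_X(\xi)=\nabla^3F(\xi)[X\xi]+AX+X^tA .
\end{equation}
Let $\mathfrak{so}(E)$ consist of the skew matrices that annihilate $\xi$ and $\ee$. Then
\begin{equation}\label{commutator}
\nabla F_X(\xi)=0,\quad\nabla^2F_X(\xi)=AX-XA\qquad\text{for }X\in\mathfrak{so}(E).
\end{equation}
Let $A_E$ be the compression of $A$ to $E$. If $F=H$ and (C2) holds, interlacing shows that the eigenvalues of $A_E$ have multiplicity at most $\mu+1$.

\begin{lemma}\label{firstorder}
Under \textup{(C1)}, the map $X\mapsto\nabla F_X(\xi)$ has rank at least $d-1$ on $\mathfrak g$.
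\end{lemma}

\begin{proof}
The choice $X=I$ gives $\nabla F(\xi)\notin\xi^\perp$. If $h'>0$ and $u\in E$, a skew $X$ with $X\xi=0$ and $X\ee=u$ gives $-h'u$. If $h'=0$ and $u\perp\xi$, a skew $X$ with $X\xi=u$ gives $(A-h)u$.

In the second case $A-h$, restricted to $\xi^\perp$, is the Hessian of $F|_{S^{d-1}}$ at a critical point. Its invertibility is exactly (C1). Indeed, $1/G$ is the radial function of $\B$, while for $F=H$ invertibility says that $h$ is not a principal radius at $h\xi$.
\end{proof}

\begin{lemma}\label{examples}
Let $d\geqslant8$, and let $M$ be positive definite with distinct eigenvalues. Then \textup{(C1)--(C3)} hold with $\mu=2$ for $H=\langle M\xi,\xi\rangle^{1/2}$. They also hold for $H=\langle M\xi,\xi\rangle/|\xi|$ if the eigenvalues lie in $[1,2)$.
\end{lemma}

\begin{proof}
In the first case the second fundamental form is a multiple of the compression of $M^{-1}$ to the tangent plane. In the second case $A$ is the compression of $2M-\langle M\xi,\xi\rangle I$ to $\xi^\perp$, which is positive definite. Interlacing gives (C2). In both cases $H|_{S^{d-1}}$ is a Morse function, so (C1) holds.

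Assume that $M$ is diagonal. For skew $X$ we have $H_X(\xi)=c(\xi)\langle S\xi,\xi\rangle$ with $c>0$, where $S=MX-XM$ runs over all symmetric matrices with zero diagonal. On these, the map in (C3) has the same kernel as $S\mapsto(S\xi,Sv)$. Choose $i,j$ with $\xi_iv_j\ne\xi_jv_i$. For each $l\ne i,j$, the entries $S_{li},S_{lj}$ can be used to prescribe $(S\xi)_l$ and $(Sv)_l$. So the rank is at least $2d-4\geqslant3d/2$.
\end{proof}

\begin{lemma}\label{dense}
Let $d\geqslant22$ and $\mu=\lfloor\sqrt{2d}\rfloor$, so that $\mu\leqslant d/2-5$. Then \textup{(C1)--(C3)} define an open and dense set of domains of positive curvature.
\end{lemma}

\begin{proof}
Openness follows from compactness. For density, consider the $3$-jets of $H|_{S^{d-1}}$ with one of the following properties.
\begin{enumerate}
\item[(i)] $h'=0$ and $A-h$ is singular on $\xi^\perp$.
\item[(ii)] $A$ has an eigenvalue of multiplicity greater than $\mu$ on $\xi^\perp$.
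\item[(iii)] $h'>0$ and, with $r=\langle A\ee,\ee\rangle$, the form
\[
S(u,u')=h'\nabla^3H(\xi)[\ee,u,u']+\langle(A-r)(A-h)u,u'\rangle
\]
has rank less than $d/2+1$ on $E$.
\end{enumerate}
Symmetric matrices of corank $k$ have codimension $k(k+1)/2$. With the $2$-jet fixed, $S$ is an affine function of the $3$-jet which takes all symmetric values. So these three semialgebraic sets have codimensions at least $d$, $\mu(\mu+3)/2$, and $(d-5)(d-3)/8$. Each exceeds $d-1$. By Thom's transversality theorem, a dense set of functions $H$ avoids all three. Such an $H$ satisfies (C1) and (C2).

To verify (C3) it is enough, by Lemma \ref{firstorder}, to show that the vectors $\nabla^2H_X(\xi)v$ with $\nabla H_X(\xi)=0$ span a space of dimension at least $d/2+1$. Let $u,u'$ be the projections of $v,Av$ to $E$. For $X\in\mathfrak{so}(E)$, the projection of $\nabla^2H_X(\xi)v$ to $E$ is $A_EXu-Xu'$. If $u'\notin\R u$, the matrices with $Xu=0$ give dimension at least $d-4$. If $u\ne0$ and $u'=cu$, we obtain the vectors $(A_E-c)Xu$, and dimension at least $d-3-(\mu+1)\geqslant d/2+1$.

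In the remaining case $v=\pm\ee$ and $A\ee=r\ee$. We may assume $h'>0$, since otherwise $\ee$ can be chosen differently. For $u\in E$ take a skew $X$ with $X\xi=u$ and $X\ee=(A-h)u/h'\in E$. By \eqref{derivatives}, $\nabla H_X(\xi)=0$ and $\langle\nabla^2H_X(\xi)\ee,u'\rangle=S(u,u')/h'$ for all $u'\in E$. Since (iii) fails, this gives the required dimension.
\end{proof}

\section{The Decoupling Exponent}\label{exponent}

Let $\Q$ be a linear space of quadratic forms on $\R^n$. For subspaces $W\subset V$, let $R(V,W)$ be the dimension of the space obtained by restricting the associated bilinear forms to $V\times W$. With $a=\dim V$ and $b=\dim W$, define
\begin{equation}\label{Gamma}
\Gamma_{q,p}(\Q)=\max_{W\subset V\subset\R^n}\Big\{a\Big(\frac12-\frac1q\Big)+b\Big(\frac12-\frac1p\Big)-\frac{2R(V,W)}p\Big\}.
\end{equation}
Enlarging $\Q$ cannot increase this number. The spaces that we need are
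\[
\Q_F(\xi)=\{\nabla^2F_X(\xi)|_{\xi^\perp}:X\in\mathfrak g,\ \nabla F_X(\xi)=0\}.
\]

Assume that the curvature is positive, and let $\vec n$ be the Gauss map. On $\partial\B$ we have $G_X(x)=|\nabla G(x)|\,H_{X^t}(\vec n(x))$. At a point where a function vanishes together with its differential, its Hessian transforms tensorially under diffeomorphisms and under multiplication by a positive function. Hence $\Q_G(x)$ and $\Q_H(\vec n(x))$ differ by a linear change of variables, and it suffices to study $\Q_H$.

\begin{lemma}\label{rank}
Let $\Q=\Q_H(\xi)$. Under \textup{(C2)} we have $2R(V,W)\geqslant b(a-\mu-3)$ if $b\geqslant2$. Under \textup{(C3)} we have $R(V,W)\geqslant d/2-(n-a)$ if $b=1$.
\end{lemma}

\begin{proof}
The second assertion follows by restricting the map in (C3) to the kernel of its first component.

For the first, use coordinates on $E$ in which $A_E$ is diagonal, with entries $\alpha_i$. By \eqref{commutator}, the restriction of $\Q$ to $E$ contains $B_{kl}(v,w)=v_kw_l+v_lw_k$ whenever $\alpha_k\ne\alpha_l$. Choose $W'\subset W\cap E$ and $W'\subset V'\subset V\cap E$ of dimensions $b-1$ and $a-1$. Let $I\subset J$ be the sets of positions of the first nonzero coordinates of vectors in $W'$ and $V'$. Then $|I|=b-1$ and $|J|=a-1$. For $i\in I$ and $j\in J$, choose $w^i\in W'$ and $v^j\in V'$ with leading coordinate $1$ in those positions.

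If $i\ne j$, then $B_{ij}(v^j,w^i)=1$, while $B_{kl}(v^j,w^i)=0$ for every other pair $\{k,l\}$ with $k+l\leqslant i+j$. By triangularity, $R(V,W)$ is at least the number of unordered pairs $\{i,j\}$ with $i\in I$, $j\in J$, and $\alpha_i\ne\alpha_j$. Each $i\in I$ has at least $c=a-\mu-2$ partners, and only pairs inside $I$ are counted twice. Thus
\[
2R(V,W)\geqslant\max\{(b-1)c,\ 2(b-1)c-(b-1)(b-2)\}.
\]
If $b\geqslant c$, the first entry is at least $b(c-1)$. If $2\leqslant b\leqslant c$, the second equals $bc+(b-2)(c-b+1)\geqslant bc$.
\end{proof}

Under the hypotheses of Theorem \ref{main} we have $d\geqslant14$. Set
\begin{equation}\label{pq}
p=2d-3\mu-8,\qquad q=\min(p,n).
\end{equation}
Then $p\geqslant d/2+7$. Hence $q\geqslant13$, $d/2<q<d$, and $q\leqslant p\leqslant2q$. For $r\in\{p,q\}$ put $\gamma_r=0$ if (C3) holds, and $\gamma_r=1/2-1/r$ otherwise.

\begin{lemma}\label{Gammabound}
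For $F\in\{G,H\}$ and $r\in\{p,q\}$,
\[
\Gamma_{q,r}(\Q_F(\xi))\leqslant n(1/2-1/q)+\gamma_r .
\]
\end{lemma}

\begin{proof}
A term of \eqref{Gamma} with $b=0$ is at most $n(1/2-1/q)$. A term with $b=1$ exceeds this by at most $1/2-1/r$. We show that there is no excess if $b\geqslant2$, or if $b=1$ and (C3) holds. Each term increases with $r$, so let $r=p$. Since $p(1-2/q)\geqslant p-4$, it suffices to prove
\begin{equation}\label{star}
b(p-2)-4R(V,W)\leqslant(n-a)(p-4).
\end{equation}

If $b=1$ and (C3) holds, the left side is at most $p-2-2d+4(n-a)\leqslant4(n-a)$. If $b\geqslant2$, it is at most $b(p+2\mu+4-2a)$. We may assume that the bracket is positive and replace $b$ by $a$. Then \eqref{star} becomes
\[
2a^2-2a(p+\mu)+n(p-4)\geqslant0 .
\]
This holds for all real $a$ if $(p+\mu)^2\leqslant2n(p-4)$. By \eqref{pq} that inequality is $2(\mu+3)^2\leqslant n(\mu+2)$, which follows from $n\geqslant2\mu+9$.
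\end{proof}

\section{Frequency Decomposition of the Remainder}\label{frequency}

Replacing $\theta$ by $\theta^{-1}$, we work with
\[
P(t,\theta)=\#\{m\in\Lambda:G(\theta m)\leqslant t\}-|\B|t^d .
\]
Let $T$ be large and $I_T=[T-1,2T+1]$. Fix a real $w\in C_0^\infty((1/2,4))$ equal to $1$ on $[2/3,3]$. For a Schwartz function $\varphi$ with spectrum in $[-2,2]$, and for $1\lesssim K\lesssim T^d$, put
\[
P_K(t,\theta)=\int w(r/T)P(r,\theta)\,K\varphi(K(t-r))\,dr .
\]
We call $P_K$ a \emph{dyadic piece} if $\widehat\varphi$ belongs to a fixed uniformly smooth family supported in $1/2\leqslant|u|\leqslant2$. The function
\[
f(x)=\int_{G(x)}^\infty w(r/T)\,K\varphi(K(t-r))\,dr
\]
lies in $C_0^\infty(\R^d)$, and Poisson summation gives
\begin{equation}\label{poisson}
P_K(t,\theta)=\sum_{m\in\Lambda}f(\theta m)-\int f=\sum_{0\ne k\in\Lambda^*}\widehat f(\theta k).
\end{equation}

\begin{lemma}\label{reduction}
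Let $\alpha_0>0$. If $\|\sup_{t\in I_T}|P_K(t,\cdot)|\|_{L^2(SO(d))}\lesssim T^{\alpha_0}$ for all dyadic pieces, then \eqref{maximal} holds for every $\alpha>\alpha_0$.
\end{lemma}

\begin{proof}
First take $\varphi\geqslant0$ with integral one, and $K=T^d$. The counting function is increasing, and the volume changes by $O(1)$ on intervals of length $2T^{1-d}$. So for $T\leqslant t\leqslant2T$,
\[
P_{T^d}(t-T^{1-d},\theta)-O(1)\leqslant P(t,\theta)\leqslant P_{T^d}(t+T^{1-d},\theta)+O(1).
\]
A dyadic partition of the frequency variable writes $P_{T^d}$ as a sum of $O(\log T)$ dyadic pieces and one term $P_{c_0}$, where $c_0$ is a small constant of our choice.

For this last term, $\nabla f$ is a superposition of the functions $w(G/T)e(-uG)\nabla G$ with $|u|\leqslant2c_0$. If $c_0$ is small, integration by parts gives $\widehat f(\theta k)=O((T|k|)^{-N})$ for $0\ne k\in\Lambda^*$. Thus $P_{c_0}=O(1)$. Summing over dyadic $T$ finishes the proof.
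\end{proof}

Fix a real $\beta\in C_0^\infty((0,\infty))$ such that $\beta(|x|)=1$ whenever $1/2\leqslant G(x)\leqslant4$.

\begin{lemma}\label{formulas}
Let $P_K$ be a dyadic piece. For $t\in I_T$,
\begin{equation}\label{physical}
P_K(t,\theta)=\int\frac{\widehat\varphi(s)}{2\pi is}\sum_{m\in\Lambda}\beta(|m|/T)\,e\big(sK(t-G(\theta m))\big)\,ds+O(1).
\end{equation}
If the curvature is positive and $K\leqslant T$, then for $g=s\theta\in\G$,
\begin{equation}\label{dual}
P_K(sT,\theta)=T^{n/2}K^{-(d+1)/2}\sum_\pm\sum_{k\in\Lambda^*,\,|k|\asymp K}a_k^\pm(g)\,e(\pm TH(gk))+O(1),
\end{equation}
where the functions $a_k^\pm$ are uniformly smooth.
\end{lemma}

\begin{proof}
The primitive $\Psi(y)=\int_{-\infty}^y\varphi$ is a Schwartz function with Fourier transform $\widehat\varphi(s)/(2\pi is)$. For $t\in I_T$ we have $f(x)=\Psi(K(t-G(x)))+O(T^{-N})$, and $f=0$ where $G\geqslant4T$. Also $\int f=O(T^{-N})$, because $\widehat\varphi$ vanishes near zero. So \eqref{physical} follows from the first equality in \eqref{poisson}.

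For \eqref{dual}, use
\[
\widehat f(\xi)=\int w(r/T)r^d\,\widehat\chi_\B(r\xi)\,K\varphi(K(t-r))\,dr
\]
and Lemma \ref{herz}. Put $W_+(r)=w(r/T)r^d\mathfrak a(r\theta k)$ and $W_-=\overline{W_+}$. Then $P_K=\sum_\pm\sum_{k\ne0}b_k^\pm e(\pm tH(\theta k))$, where
\begin{equation}\label{bk}
b_k^\pm=\int W_\pm(t-y/K)\,e(\mp yH(\theta k)/K)\,\varphi(y)\,dy .
\end{equation}
We have $|\widehat W_\pm(u)|\lesssim T^{d+1}(1+T|u|)^{-N}$. By Plancherel's theorem, $b_k^\pm=O((T|k|)^{-N})$ unless $H(\theta k)/K\in[1/4,4]$. For $|k|\asymp K$ and $t=sT$, differentiation under the integral shows that every derivative of $b_k^\pm$ in $(s,\theta)$ is $O(T^{n/2}K^{-(d+1)/2})$.
\end{proof}

\section{The Case of Positive Curvature}\label{positive}

Assume the hypotheses of Theorem \ref{main}, and let $p,q,\gamma_p,\gamma_q$ be as in \S\ref{exponent}. Put $K_0=T^{(d-1)/(d+1)}$. We use \eqref{dual} below this frequency and \eqref{physical} above it.

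\begin{claim}\label{low}
If $K\leqslant K_0$, then
\[
\big\|\sup_{t\in I_T}|P_K|\big\|_{L^p(SO(d))}\lesssim T^{n/2+\eps}(TK^2)^{1/p}K^{-1/2+\gamma_pd/n}.
\]
\end{claim}

\begin{claim}\label{high}
If $K>K_0$, then
\[
\big\|\sup_{t\in I_T}|P_K|\big\|_{L^q(SO(d))}\lesssim T^{n/2+\eps}(T^3K_0^2)^{1/q}K_0^{-1/2+\gamma_qd/n}.
\]
\end{claim}

\begin{proof}[Proof of Theorems \ref{main} and \ref{generic}]
We always have $\gamma_rd/n\leqslant1/2-1/r+1/(2n)$. So both bounds are $O(T^{n/2+4/q+1/(2d)+\eps})$, and $4/q+1/(2d)<9/d$.

Under (C3) the first bound is $O(T^{n/2+1/p+\eps})$. The second is then $O(T^{n/2+\eps})$, because
\[
\frac5q\leqslant\frac5{13}<\frac{13}{30}\leqslant\frac{d-1}{2(d+1)} .
\]
Lemma \ref{reduction} now gives Theorem \ref{main}. Theorem \ref{generic} follows from it by Lemmas \ref{examples} and \ref{dense}.
\end{proof}

Both claims use the same localization. Let $F\in\{G,H\}$, let $L$ be a lattice, and let $(g_0,\xi_0)\in\G\times S^{d-1}$. The derivative of $F(\exp(uX)g_0\xi)$ at $u=0$ is $F_X(g_0\xi)$. By Lemma \ref{firstorder}, the phase $F(g\xi)$ misses the surjectivity hypothesis of Proposition \ref{decoupling} by at most one dimension. So there is $\ell\in L^*$ such that
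\begin{equation}\label{phase}
\phi(g,y;\xi)=F(g\xi)+y\langle\ell,\xi\rangle,\qquad y\in\R,
\end{equation}
satisfies that hypothesis at $(g_0,0;\xi_0)$. Its space of quadratic forms contains a copy of $\Q_F(g_0\xi_0)$, so Lemma \ref{Gammabound} applies. Let $\eta$ be the radius given by Proposition \ref{decoupling}; we are free to decrease it.

Consider a sum over $k\in L$ with $|k|\asymp Y$, as a function on $\G$. By compactness, a smooth partition of unity in $g$ and a partition of the set of $k$ divide it into $O(1)$ \emph{localized sums}. In each of them, for some $(g_0,\xi_0)$ and some $Y'\asymp Y$, the variable $g$ stays within $\eta/2$ of $g_0$, and $k/Y'$ stays within $\eta/2$ of $\xi_0$. For each localized sum fix $\beta_0\in C_0^\infty((-\eta/2,\eta/2))$ equal to $1$ near zero.

We also use the Bernstein--Nikolskii inequality $\|u\|_\infty^r\lesssim D\|u\|_r^r$. It holds for functions on $\R$ with spectrum in $[-D,D]$, and for trigonometric polynomials on $\R/\Z$ of degree at most $D$, where $D\geqslant1$.

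\begin{proof}[Proof of Claim \ref{low}]
By \eqref{dual} we may assume $K\geqslant1$. The function $t\mapsto P_K(t,\theta)$ has spectrum in $[-2K,2K]$, and it is $O((T+|t|)^{-N})$ outside $[T/8,8T]$. Hence
\[
\sup_t|P_K(t,\theta)|^p\lesssim TK\int_{1/8}^8|P_K(sT,\theta)|^p\,ds+1 .
\]
The two signs in \eqref{dual} are interchanged by complex conjugation. So take $F=H$ and $L=\Lambda^*$, and for a localized sum put
\[
f(g,x)=\sum_ka_k(g)\,e(TH(gk)+x\langle\ell,k\rangle).
\]
It suffices to show that
\begin{equation}\label{lowgoal}
\|f(\cdot,0)\|_p\lesssim T^\eps K^{1/p}\sigma^{-n/2-\gamma_p},\qquad\sigma=K^{-d/n}.
\end{equation}

In the variable $x$, the function $f$ is a trigonometric polynomial of degree $O(K)$. Thus $|f(g,0)|^p\lesssim K\int_0^1|f(g,x+Ty)|^p\,dx$ for every $y$, and
\[
\|f(\cdot,0)\|_p\lesssim K^{1/p}\sup_x\|\beta_0(y)f(g,x+Ty)\|_{L^p(dg\,dy)} .
\]
For fixed $x$, the function on the right has the form treated in Proposition \ref{decoupling}, with the phase \eqref{phase}, $\lambda\asymp TK$, and $\|\nu\|\lesssim K^d$. The condition $\sigma\gtrsim\lambda^{-1/2}$ follows from $K\leqslant K_0$.

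Let $\tau$ be a $\sigma$-sector and $\zeta\in\tau$ any unit vector. The points $k\in\tau$ in our sum lie within $O(K\sigma)=O(K^{-1/n})$ of $\R\zeta$. So $\|f_\tau\|_p\lesssim\N_K(\zeta)$, in the notation of Lemma \ref{tubes}. Averaging over $\zeta$ and applying that lemma, we get
\[
\sum_\tau\|f_\tau\|_p^q\lesssim\sigma^{-n}\int_{S^{d-1}}\N_K^q\lesssim\sigma^{-n}.
\]
Proposition \ref{decoupling} and Lemma \ref{Gammabound} now yield \eqref{lowgoal}.
\end{proof}

\begin{proof}[Proof of Claim \ref{high}]
We allow losses $T^{O(\eps)}$. Put $U=K_0T^{-\eps}$ and $\sigma=K_0^{-d/n}$. Then
\begin{equation}\label{scales}
T\sigma=K_0^{1/n},\qquad T\sigma^2=K_0^{-1},\qquad\sigma^{-n/2}=T^{n/2}K_0^{-1/2}.
\end{equation}

{\bf Step 1.} We restrict \eqref{physical} to a shell of thickness $1/U$. Choose a real even Schwartz function $\chi$ with spectrum in $[-1,1]$ and $\chi(u)=1+O(|u|^N)$, where $N>d/\eps$. For $1/2\leqslant|s|\leqslant2$, the $s$-derivatives of $1-\chi(sUu)$ of orders $0,\dots,N$ are $O(|Uu|^N)$. Integrating by parts $N$ times gives
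\[
\int\frac{\widehat\varphi(s)}{2\pi is}\,e(sKu)(1-\chi(sUu))\,ds=O((U/K)^N)=O(T^{-d}),
\]
uniformly in $u$. So we may insert $\chi(sU(t-G(\theta m)))$ in \eqref{physical}. Define
\[
\mathcal E(g,t)=\sum_{m\in\Lambda}\beta(|m|/T)\,e(KG(gm))\,\chi(U(G(gm)-t)).
\]
Then $|P_K(t,\theta)|\lesssim1+\int_{1/2}^2|\mathcal E(s\theta,st)|\,ds$ for $t\in I_T$. As a function of $t$, $\mathcal E$ has spectrum in $[-U,U]$ and decays rapidly for $|t|\geqslant CT$. Therefore
\begin{equation}\label{step1}
\big\|\sup_{t\in I_T}|P_K|\big\|_q\lesssim(UT)^{1/q}\sup_t\|\mathcal E(\cdot,t)\|_{L^q(\G)}+1 .
\end{equation}

{\bf Step 2.} Fix $t$, take $F=G$ and $L=\Lambda$, and consider a localized sum of $\mathcal E$ with cut-off $a(g)$. It equals $f(g,0,0)$, where
\[
f(g,x,y)=a(g)\sum_m\beta(|m|/T)\,e(KG(gm)+x\langle\ell,m\rangle)\,\chi(U(\phi(g,y;m)-t)).
\]
In the variable $y$ this function is $O(T^d)$ and has spectrum in $[-CUT,CUT]$. Reproducing it with a Schwartz kernel of width $1/(UT)$ and using H\"older's inequality, we find
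\[
|f(g,0,0)|^q\lesssim UT\int|\beta_0(y)f(g,0,y)|^q\,dy+1 .
\]
In the variable $x$ it is a trigonometric polynomial of degree $O(T)$. As in the previous proof, it follows that
\begin{equation}\label{step2}
\|f(\cdot,0,0)\|_q\lesssim(UT^2)^{1/q}\sup_x\|\beta_0(y)f(g,x+Ky,y)\|_{L^q(dg\,dy)}+1 .
\end{equation}

By Fourier inversion, $f(g,x+Ky,y)$ equals
\[
a(g)\sum_m\beta(|m|/T)e(x\langle\ell,m\rangle)\int\widehat\chi(u)\,e(-uUt)\,e\big((K+uU)\phi(g,y;m)\big)\,du .
\]
So Proposition \ref{decoupling} applies, with both exponents equal to $q$ and $\lambda=KY'\asymp KT$. The measure $\nu$ has mass $O(T^d)$ and is carried by the points $(1+uU/K)m/Y'$, $|u|\leqslant1$. For large $T$ these lie within $\eta$ of $\xi_0$. By \eqref{scales}, $\sigma\gtrsim\lambda^{-1/2}$. Sectors are cones, so $f_\tau$ is the part of the sum with $m\in\tau$, and
\[
|f_\tau(g,y)|\lesssim\sum_{m\in\tau\cap\Lambda,\ |m|\asymp T}|\chi(U(\phi(g,y;m)-t))| .
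\]

{\bf Step 3.} Fix $g$ and $y$. If $\eta$ is small, $\phi=\phi(g,y;\cdot)$ is the gauge of a convex domain of positive curvature, with uniform bounds. So $v(\zeta)=\nabla\phi(\zeta)/|\nabla\phi(\zeta)|$ is a diffeomorphism of $S^{d-1}$ with Jacobian $\asymp1$, and $\langle v(\zeta),\zeta\rangle\gtrsim1$.

Let $\zeta\in\tau$ be a unit vector. Every $m\in\tau$ with $|m|\asymp T$ lies within $O(T\sigma)$ of $\R\zeta$ and satisfies $\phi(m)=\langle\nabla\phi(\zeta),m\rangle+O(T\sigma^2)$. By \eqref{scales}, those $m$ for which $\phi(m)$ belongs to a given interval of length $1/K_0$ lie in a translate of the slab
\[
\{z:|z|\lesssim K_0^{1/n},\ |\langle z,v(\zeta)\rangle|\lesssim1/K_0\}.
\]
This slab has volume $\asymp1$. Its indicator function has a nonnegative Schwartz majorant whose Fourier transform is $O(1)$ and is supported in
\[
\{k:|\langle k,v(\zeta)\rangle|\leqslant K_0,\ \dist(k,\R v(\zeta))\leqslant K_0^{-1/n}\}.
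\]
By Poisson summation, each translate contains $O(\N_{K_0}(v(\zeta)))$ points of $\Lambda$. Thus $|f_\tau(g,y)|\lesssim(K_0/U)\N_{K_0}(v(\zeta))$. Averaging over $\zeta\in\tau$ and applying Lemma \ref{tubes}, we obtain
\[
\sum_\tau|f_\tau(g,y)|^q\lesssim T^{q\eps}\sigma^{-n}.
\]
By Proposition \ref{decoupling} and Lemma \ref{Gammabound}, the norm on the right of \eqref{step2} is $\lesssim T^{O(\eps)}\sigma^{-n/2-\gamma_q}$. The claim follows from \eqref{scales}, \eqref{step1}, and \eqref{step2}.
\end{proof}

\section{The Case of Vanishing Curvature}\label{vanishing}

\begin{proof}[Proof of Theorem \ref{flat}]
Put $S(g)=\sum_{m\in\Lambda}\beta(|m|/T)e(KG(gm))$. By \eqref{physical},
\[
\sup_{t\in I_T}|P_K(t,\theta)|\lesssim1+\int_{1/2}^2|S(s\theta)|\,ds .
\]
By Lemma \ref{reduction} it suffices to prove
\begin{equation}\label{L2}
\int_{SO(d)}\int_{1/2}^2|S(s\theta)|^2\,ds\,d\theta\lesssim T^{d+1+\eps}.
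\end{equation}
Let $\lambda=KT$, $\sigma=\max(\lambda^{-1/2},T^{-1})$, and $R=T\sigma\geqslant1$. A smooth partition of unity adapted to cubes $\Box$ of side $R$ gives $S=\sum_\Box S_\Box$, with $O(\sigma^{-d})$ terms. Let $T\xi_\Box$ be the center of $\Box$.

{\bf Step 1.} Cover the region of integration in \eqref{L2} by boundedly overlapping balls of radius $\lambda^{-1/2}$. Let $\psi\geqslant0$ be a bump function adapted to one of them, with center $g_0$. Let $J(\xi)$ be the gradient of $g\mapsto G(g\xi)$ at $g_0$. If $|J(\xi_\Box)-J(\xi_{\Box'})|\geqslant T^\eps\sigma$, termwise integration by parts gives $\int\psi S_\Box\overline{S_{\Box'}}=O(T^{-N})$. Indeed, after the ball is rescaled to unit size, each phase has gradient $\gtrsim T^\eps$ and bounded higher derivatives.

By Lemma \ref{firstorder}, $J$ has rank at least $d-1$ everywhere. By compactness, the preimage of a ball of radius $\rho$ meets $\{|\xi|\asymp1\}$ in measure $O(\rho^{d-1})$, uniformly in $g_0$. So for each $\Box$ only $O(T^{d\eps}\sigma^{-1})$ cubes $\Box'$ remain. By the Cauchy--Schwarz inequality, the left side of \eqref{L2} is
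\[
\lesssim T^{d\eps}\sigma^{-1}\sum_\Box\|S_\Box\|_{L^2(\G)}^2+1 .
\]

{\bf Step 2.} Since $\sigma^{-1}\leqslant T$, it remains to show that the last sum is $O(T^d)$. If $K\geqslant T$, then $R=1$ and this is trivial. Otherwise $R^2=T/K$. For $x\in\Box$, the function $KG(g\,\cdot)$ differs from its linearization at $x$ by a function whose derivatives of order $j$ are $O(R^{-j})$ near $\Box$. Poisson summation gives
\[
|S_\Box(g)|\lesssim R^d\,\Xi(Kg^t\nabla G(gx)),\qquad\Xi(\xi)=\sum_{k\in\Lambda^*}(1+R|\xi-k|)^{-d-1}.
\]
Note that $\Xi\lesssim1$. We square, average over $x\in\Box$, sum over $\Box$, and replace $\theta x$ by $x$. This yields
\[
\sum_\Box|S_\Box(s\theta)|^2\lesssim R^d\int_{|x|\asymp T}\Xi(Ks\theta^t\nabla G(x))\,dx .
\]
For fixed $x$ and $s\theta\in\G$, the vector $Ks\theta^t\nabla G(x)$ is distributed with density $O(K^{-d})$ in a ball of radius $O(K)$. The integral of $\Xi$ over that ball is $O(K^dR^{-d})$. Integration over $\G$ therefore gives $O(T^d)$.
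\end{proof}

\section{The Lower Bound}\label{omega}

\begin{proof}[Proof of Theorem \ref{lower}]
A rotation only conjugates $M$, so we may take $\theta=I$. By the pigeonhole principle there are arbitrarily large $R$ for which the sphere $|k|=R$ contains $\gtrsim R^{d-2}$ points of $\Z^d$. Fix such an $R$ and put $K=3R/2$. Take $\widehat\varphi\geqslant0$ supported in $[1/2,2]$ and equal to $1$ on $[2/3,4/3]$. With $\kappa$ as in Lemma \ref{herz}, put
\[
\Phi(t)=\sum_{k\ne0}c_ke(tH(k)),\qquad c_k=\kappa(k)^{-1/2}|k|^{-(d+1)/2}\widehat\varphi(H(k)/K)\geqslant0 .
\]
Then
\begin{equation}\label{masses}
\Phi(0)\lesssim R^{(d-1)/2},\qquad\sum_{|k|=R}c_k\gtrsim R^{(d-5)/2}.
\end{equation}
Let $T=t\geqslant K$. Replacing $W_\pm(t-y/K)$ by $W_\pm(t)$ in \eqref{bk}, and $\mathfrak a$ by its leading term, changes $b_k^\pm$ by $O(t^{n/2}K^{-(d+1)/2}(tK)^{-1})$. Hence, with a constant $c\ne0$,
\begin{equation}\label{PPhi}
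P_K(t,I)=c\,t^{n/2}\big(\Phi(t)+O(R^{(d-3)/2}/t)\big).
\end{equation}

On the sphere $|k|=R$ we have
\[
RH(k)=M_{dd}R^2+\sum_{i\leqslant j,\ (i,j)\ne(d,d)}\beta_{ij}k_ik_j
\]
with real $\beta_{ij}$. There are $D-1$ of these coefficients, where $D=d(d+1)/2$. Let $L$ be a large constant. Sort the positive integers $l$ according to the fractional parts of $lL\beta_{ij}$, to precision $c_1R^{-2}$, and that of $lLM_{dd}R^2$, to precision $c_1$. Here $c_1>0$ is small in terms of $d$. There are $O(R^{2D-2})$ classes.

So there is a set $\mathcal T$ of at least $LR^2$ numbers $t=lLR$, with $l\lesssim LR^{2D}$, such that $(t-t')H(k)$ is within $1/6$ of an integer whenever $t,t'\in\mathcal T$ and $|k|=R$. By positivity,
\[
\sum_{t,t'\in\mathcal T}\Phi(t-t')=\sum_kc_k\Big|\sum_{t\in\mathcal T}e(tH(k))\Big|^2\geqslant\frac12|\mathcal T|^2\sum_{|k|=R}c_k .
\]
By \eqref{masses} the right side is $\gtrsim|\mathcal T|^2R^{(d-5)/2}$, while the terms with $t=t'$ contribute $O(|\mathcal T|^2R^{(d-5)/2}/L)$. For large $L$ we obtain a number $t$ with
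\[
LR\leqslant t\lesssim L^2R^{d^2+d+1},\qquad|\Phi(t)|\gtrsim R^{(d-5)/2},
\]
where the constants do not depend on $L$. The error term in \eqref{PPhi} is $O(R^{(d-5)/2}/L)$. Fixing $L$ large enough, we conclude that
\[
\sup_{t/2\leqslant r\leqslant4t}|P_\B(r)|\gtrsim|P_K(t,I)|\gtrsim t^{n/2}R^{(d-5)/2}\gtrsim t^{\frac n2+\frac{d-5}{2(d^2+d+1)}} .
\]
Now let $R\to\infty$.
\end{proof}

\appendix

\section{Auxiliary Lemmas}\label{appA}

The first lemma is the classical stationary phase expansion; see \cite[\S7.7]{Ho}. We write $\chi_\B$ for the indicator function of $\B$.

\begin{lemma}\label{herz}
Suppose that the curvature is positive, and let $\kappa(\xi)$ be the Gaussian curvature at the point with exterior normal $\xi/|\xi|$. For $|\xi|\geqslant1$,
\[
\widehat\chi_\B(\xi)=\mathfrak a(-\xi)e(H(-\xi))+\overline{\mathfrak a(\xi)}e(-H(\xi)),
\]
where $|\partial^\nu\mathfrak a(\xi)|\lesssim_\nu|\xi|^{-(d+1)/2-|\nu|}$ for all $\nu$. Moreover, for a constant $c\ne0$,
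\[
\mathfrak a(\xi)=c\,\kappa(\xi)^{-1/2}|\xi|^{-(d+1)/2}(1+O(1/|\xi|)).
\]
\end{lemma}

The next lemma is the upper bound in \cite[Theorem 1.1]{GOZZ}.

\begin{lemma}\label{gozz}
Let $2\leqslant q\leqslant p<\infty$, and let $\mathbf Q=(Q_1,\dots,Q_m)$ be a basis of a nonzero space $\Q$ of quadratic forms on $\R^n$. There is $c>0$ with the following property. Partition $[0,1]^n$ into dyadic cubes $\Box$ of side $\delta$. Let $f_\Box\in L^p(\R^{n+m})$ have spectrum within $c\delta^2$ of $\{(v,\mathbf Q(v)):v\in\Box\}$. Then
\[
\Big\|\sum f_\Box\Big\|_p\lesssim_{\mathbf Q,p,q,\eps}\delta^{-\Gamma_{q,p}(\Q)-\eps}\Big(\sum\|f_\Box\|_p^q\Big)^{1/q}.
\]
\end{lemma}

In \cite{GOZZ} the exponent is written as the maximum of
\[
a(1-1/p-1/q)-\mathfrak d\,(1/2-1/p)-2(m-m')/p .
\]
Here $\mathfrak d$ is the least number of variables on which an $m'$-dimensional subspace of $\Q$ can depend, after restriction to an $a$-dimensional subspace $V$. Let $W\subset V$ be the common radical of the restricted forms. Then $a-\dim W\leqslant\mathfrak d$ and $R(V,W)\leqslant m-m'$. So that exponent is at most \eqref{Gamma}.

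The last lemma counts lattice points in tubes of volume $\asymp1$.

\begin{lemma}\label{tubes}
Fix $C\geqslant1$. For $K\geqslant1$ and $v\in S^{d-1}$ let
\[
\N_K(v)=\#\{k\in\Lambda^*:|k|\leqslant CK,\ \dist(k,\R v)\leqslant CK^{-1/n}\}.
\]
If $0<q<d$, then $\int_{S^{d-1}}\N_K^q\lesssim1$ uniformly in $K$.
\end{lemma}

\begin{proof}
Put $\rho=K^{-1/n}$, and suppose that $\N_K(v)\geqslant u$ with $u$ large. Let $W$ be the span of the points counted, $j\geqslant1$ its dimension, and $\Delta$ the covolume of $\Lambda^*\cap W$ in $W$. A symmetric convex body whose lattice points span the space contains $O(\text{volume}/\text{covolume})$ of them. Hence
\[
u\lesssim\Delta^{-1}\rho^{j-1}\min\big(K,\rho/\dist(v,W)\big).
\]
Since $\rho^nK=1$ and $u$ is large, we have $j<d$. Moreover $\Delta\lesssim\Delta_0:=\rho^{j-1}K/u$, and $v$ lies in a neighborhood of $W$ of measure $O((\rho^j/(u\Delta))^{d-j})$.

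By Schmidt \cite{S2}, there are $O(\Delta^d)$ primitive sublattices of rank $j$ and covolume at most $\Delta$. Summing over dyadic $\Delta$, we bound the measure of such $v$ by a constant times
\[
\Delta_0^j(\rho^j/u)^{d-j}=(\rho^nK)^ju^{-d}=u^{-d}.
\]
This proves the lemma.
\end{proof}

\section{Decoupling with Variable Coefficients}\label{appB}

Let $\xi_0\in S^{d-1}$. Let $\phi(\omega,\xi)$ be real and smooth near $(\omega_0,\xi_0)\in\R^l\times\R^d$, and homogeneous of degree one in $\xi$. Identify $\xi_0^\perp$ with $\R^n$. A \emph{$\sigma$-sector} is the cone generated by $\xi_0+\Box$, where $\Box\subset\xi_0^\perp$ is a half-open dyadic cube with side in $(\sigma/2,\sigma]$.

\begin{proposition}\label{decoupling}
Assume that $Z\mapsto\partial_Z\nabla_\xi\phi(\omega_0,\xi_0)$ maps $\R^l$ onto $\R^d$. Let $\Q$ consist of the forms $\partial_Z\nabla_\xi^2\phi(\omega_0,\xi_0)|_{\xi_0^\perp}$ with $Z$ in the kernel of this map, and assume $\Q\ne0$. For $2\leqslant q\leqslant p<\infty$ and $\eps>0$ there is $\eta>0$ with the following property.

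Let $\nu$ be a complex measure on $B(\xi_0,\eta)$, and let $a(\cdot,\xi)$ be uniformly smooth and supported in $B(\omega_0,\eta)$. For $\lambda\geqslant1$ put
\[
f(\omega)=\int a(\omega,\xi)\,e(\lambda\phi(\omega,\xi))\,d\nu(\xi),
\]
and let $f_\tau$ be the same integral over $\tau$. If $\lambda^{-1/2}\lesssim\sigma\leqslant1$, then
\[
\|f\|_p\lesssim\lambda^\eps\sigma^{-\Gamma_{q,p}(\Q)}\Big(\sum_\tau\|f_\tau\|_p^q\Big)^{1/q}+\lambda^{-N}\|\nu\| ,
\]
where $\tau$ runs over the $\sigma$-sectors.
\end{proposition}

\begin{proof}
Put $\Gamma=\Gamma_{q,p}(\Q)\geqslant0$. Write $\xi=r(\xi_0+\zeta)$ with $\zeta\in\xi_0^\perp$, and abbreviate $\phi(\omega,\xi_0+\zeta)$ to $\phi(\omega,\zeta)$. On the support of $\nu$ we have $r=1+O(\eta)$ and $\zeta=O(\eta)$.

By the hypothesis and Euler's identity, there are linear maps $z,z'$ of $\omega$ such that, for all small $\zeta_1$,
\begin{equation}\label{chart}
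s=\phi(\omega,\zeta_1),\qquad y=\nabla_\zeta\phi(\omega,\zeta_1),\qquad z,\qquad z'
\end{equation}
are coordinates on a fixed ball about $\omega_0$, with bounds uniform in $\zeta_1$. For $\zeta_1=0$, the coordinate directions of $z,z'$ at $\omega_0$ span the kernel in the statement. So we may arrange that $\mathbf Q=\frac12\nabla_z\nabla_\zeta^2\phi(\omega_0,0)$ is a basis of $\Q$.

{\bf Step 1.} We choose first a small dyadic $\delta$, and then $\eta$. We claim that, for every $\rho$-sector $\tau$ with dyadic $\rho\in[\lambda^{-1/2+\eps},\eta]$,
\begin{equation}\label{onestep}
\|f_\tau\|_p\leqslant\delta^{-\Gamma-\eps}\Big(\sum_{\tau'\subset\tau}\|f_{\tau'}\|_p^q\Big)^{1/q}+O(\lambda^{-N}\|\nu\|),
\end{equation}
where $\tau'$ runs over the $\delta\rho$-sectors.

We may assume that $\tau$ meets the support of $\nu$. Write its cube as $\{\zeta_1+\rho v:v\in[0,1)^n\}$, and use the coordinates \eqref{chart}. By Taylor's formula,
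\[
\phi(\omega,\zeta_1+\rho v)=s+\rho\langle y,v\rangle+\rho^2\psi(\omega,v).
\]
Here $\psi$ is uniformly smooth, and $\nabla_z\psi=\mathbf Q(v)+O(\eta)$ on $B(\omega_0,\eta)$. These bounds do not depend on $\delta$ or $\eta$.

Fix $s$ and $z'$, and take the Fourier transform of $a\,e(\lambda\phi)$ in $(y,z)$ at the point $(\lambda\rho Y,\lambda\rho^2Z)$. Up to an additive constant, the phase is $\lambda\rho^2$ times
\[
r\psi+\rho^{-1}\langle rv-Y,y\rangle-\langle Z,z\rangle .
\]
Suppose that $|(Y,Z)-(v,\mathbf Q(v))|\geqslant C_1\eta$, where $C_1$ is a large constant depending only on $\phi$. Since $\rho\leqslant\eta$, the gradient of the displayed function is then $\gtrsim_\eta1+|Y|+|Z|$. Its higher derivatives are bounded, and $\lambda\rho^2\geqslant\lambda^{2\eps}$. By integration by parts, the Fourier transform is $O(\lambda^{-N}(1+|Y|+|Z|)^{-N})$.

By the Hausdorff--Young inequality, each $f_{\tau'}$ is therefore within $O(\lambda^{-N}\|\nu\|)$, in $L^p(dy\,dz)$, of a function whose rescaled spectrum lies within $C_1\eta$ of the graph of $\mathbf Q$ over the corresponding $\delta$-cube. If $C_1\eta\leqslant c\delta^2$, Lemma \ref{gozz} applies. We integrate in $s,z'$ by Minkowski's inequality, using $q\leqslant p$, and return to the variable $\omega$. This gives \eqref{onestep} with the factor $C_\eps\delta^{-\Gamma-\eps/2}$, where $C_\eps$ is independent of $\delta$ and $\eta$. Now choose $\delta$ with $C_\eps\leqslant\delta^{-\eps/2}$, and then $\eta$ small enough.

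{\bf Step 2.} If $\sigma>\eta$, only $O(1)$ sectors contribute and there is nothing to prove. Otherwise begin with the $O(1)$ contributing sectors of the largest dyadic size $\rho\leqslant\eta$. Apply \eqref{onestep} repeatedly, as long as $\delta\rho\geqslant\max(\sigma,\lambda^{-1/2+\eps})$. The accumulated factor is $O(\sigma^{-\Gamma-\eps})$. The errors remain negligible, since they are multiplied by at most a fixed power of $\lambda$.

At the end, each sector contains $O(\lambda^{n\eps})$ of the $\sigma$-sectors. The triangle inequality and H\"older's inequality give the result with $\lambda^{O(\eps)}$ in place of $\lambda^\eps$, which suffices.
\end{proof}

\end{document}
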